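\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\K}{\mathcal K}
\newcommand{\xx}{\mathbf x}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\sgn}{sgn}

\title[Area inequality for minimal tori]{Sharp area inequality for minimal tori in $\mathbb S^n$ and extremal metrics on $\mathbb T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a minimal torus in a unit sphere of any dimension has area at least $2\pi^2$, with equality only for the Clifford torus. This is the Willmore inequality for minimal tori in arbitrary codimension. As a consequence, $4\pi^2$ is the smallest critical value of all the normalized Laplace eigenvalues of the torus.
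\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed connected surface of area $A_g(M)$, and let
$$
0=\lambda_0<\lambda_1\leq\lambda_2\leq\dots
$$
be the eigenvalues of $-\Delta_g$. A metric that is extremal, that is, critical, for the functional $\lambda_k(g)A_g(M)$ is induced up to scale by a minimal immersion into a unit sphere $\Sp^n$. The critical value is twice the area of the immersion \cite{Nad96,EI08}. The dimension $n$ is not known in advance. So the problem calls for information on the areas of minimal surfaces that holds in every codimension.

For $M=\Sp^2$ this information was supplied by Calabi \cite{Cal} and Barbosa \cite{Bar}: all the areas are multiples of $4\pi$. The lowest critical value is Hersch's $8\pi$ \cite{Her}. Nadirashvili and Sire \cite{NS} used the quantization in their proof that $\sup\lambda_3A_g=24\pi$. The relation between the area and the spectrum of minimal spheres then led to the suprema of all eigenvalues on the sphere \cite{KNPP} and on the projective plane \cite{Kar}.

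On the torus the supremum is known for $\lambda_1$ \cite{Nad96} and, by a recent preprint, for $\lambda_2$ \cite{Pig}. There is no such quantization, however, and to our knowledge even the lowest critical value has not been determined. We prove the following.

\begin{theorem}\label{main}
Let $\Phi:\mathbb T^2\to\Sp^n$ be a minimal immersion, possibly branched, with $n$ arbitrary. Then
$$
\operatorname{Area}(\Phi)\geq 2\pi^2 .
$$
Equality holds if and only if $\Phi$ is an embedding onto a Clifford torus in a great three-sphere.
\end{theorem}

By the correspondence recalled above, this gives the lowest critical value.

\begin{corollary}
If a metric $g$ on $\mathbb T^2$ is extremal for $\lambda_k$, for some $k\geq1$, then $\lambda_k(g)A_g(\mathbb T^2)\geq4\pi^2$. Equality holds only for the first positive eigenvalue of a square flat torus.
\end{corollary}

The area of a minimal surface in $\Sp^n$ is its Willmore energy $\int|H|^2$ in $\R^{n+1}$. Thus Theorem \ref{main} is the Willmore conjecture, in all codimensions, for tori that are minimal in a sphere. For $n=3$ the whole conjecture was proved by Marques and Neves \cite{MN}, and we use their result. Their min-max argument depends on the surface separating the sphere. For $n\geq4$ the inequality was obtained for the conformal classes in a bounded region of moduli space by Li and Yau \cite{LY} and by Montiel and Ros \cite{MR}. Kusner and Wang \cite{KW} showed that the Clifford torus has the least Morse index among minimal tori in $\Sp^4$. We do not treat tori that are not minimal.

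As in \cite{NS}, the proof compares the area of the immersion with the position of the eigenvalue $2$ in its spectrum, and the delicate case lies in $\Sp^4$. Small area allows at most seven eigenvalues in $[0,2]$. Outside $\Sp^3$ this leaves two possibilities. Either $\lambda_1=2$, a situation understood since \cite{MR,EI00}, or
$$
n=4,\qquad \lambda_1<2=\lambda_2=\dots=\lambda_6<\lambda_7 .
$$
Most of the paper is devoted to excluding the second one.

The equilateral flat torus in $\Sp^5$ suggests what the next area should be.

\subsection*{Conjecture} A minimal torus in $\Sp^n$ other than the Clifford torus has area at least $4\pi^2/\sqrt3$.

\section{Minimal immersions and their spectrum}

The following known results are used in the proof. Part (1) is the monotonicity formula, see \cite{LY}. Part (2) is \cite[Theorem B]{MN}. Part (3) is due to Cheng, Li and Yau \cite{CLY}, and (4) is a form of the inequality of Cheng and Yang \cite{CY}; see also \cite{HS}.

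\begin{theorem}\label{known}
Let $\Phi:M\to\Sp^n$ be a branched minimal immersion of a closed connected surface, with induced metric $g$.
\begin{enumerate}
\item If $A_g(M)<8\pi$, then $\Phi$ is an unbranched embedding.
\item If $n=3$, $\Phi$ is an embedding and $M$ has positive genus, then $A_g(M)\geq2\pi^2$, with equality only for the Clifford torus.
\item If $\Phi$ is an embedding, then for every $t>0$
$$
\sum_{j\geq0}e^{-t\lambda_j}\leq\frac{A_g(M)}{4\pi}\sum_{l\geq0}(2l+1)e^{-tl(l+1)} .
$$
\item If $\Phi$ is an embedding and $R(z)=\sum_{j\geq0}(z-\lambda_j)_+^2$, then $R(z)/(z+1)^3$ is nondecreasing for $z\geq0$.
\end{enumerate}
\end{theorem}

Since the constants matter, we recall the proofs of (3) and (4). Write the heat kernel of $\Sp^2$ as a function $q_t$ of the cosine of the distance. Its second derivative $q_t''$ is a positive multiple of the heat kernel of $\Sp^6$. For $o\in M$ and $f=\langle\Phi,\Phi(o)\rangle$ we get
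$$
(\partial_t-\Delta_g)\,q_t(f)=q_t''(f)\,\big(1-f^2-|\nabla f|_g^2\big)\geq0 .
$$
Also $q_t(f)\to\delta_o$ as $t\to0$. So the heat kernel of $M$ at $(o,o)$ is at most $q_t(1)$, and (3) follows.

For (4), let $\phi_j$ be orthonormal eigenfunctions and put $\pi_{ij}=|\int\phi_i\phi_j\Phi\,dA_g|^2$. From $(-\Delta_g-\lambda_i)(\phi_i\Phi)=2\phi_i\Phi-2\,d\Phi(\nabla^g\phi_i)$ we obtain
$$
\sum_j\pi_{ij}(\lambda_j-\lambda_i)=2,\qquad \sum_j\pi_{ij}(\lambda_j-\lambda_i)^2=4(\lambda_i+1).
$$
Therefore
$$
6R(z)-2(z+1)R'(z)=\sum_{\lambda_i<z}\sum_j\pi_{ij}(z-\lambda_i)(z-\lambda_j)(\lambda_j-\lambda_i).
$$
The terms with $\lambda_j<z$ cancel in pairs and the others are nonpositive. This proves (4).

\medskip

From now on $M=\R^2/\Gamma$ is a torus with conformal coordinates $\xx=(x,y)$, and $\Phi:M\to\Sp^n$ is a minimal embedding. We assume that $n\geq3$ and that $\Phi$ is \emph{full}, meaning that its image spans $\R^{n+1}$. The symbols $\nabla$, $\Delta=\partial_x^2+\partial_y^2$ and $\int$ refer to the flat metric, which we scale to have area one. The word periodic means $\Gamma$-periodic. Put
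$$
V=|\nabla\Phi|^2,\qquad L=-\Delta-V,\qquad Q(u)=\int\big(|\nabla u|^2-V|u|^2\big).
$$
Then $g=\frac V2(dx^2+dy^2)$ and $L\Phi=0$. The index $\ind\Phi$ of $Q$ on real functions is the number of $j\geq0$ with $\lambda_j<2$. The space $\K$ of periodic solutions of $Lu=0$ is the eigenspace of the eigenvalue $2$, and we denote its dimension by $\nul\Phi$. It contains the functions
$$
\psi_b=\langle\Phi,b\rangle,\qquad b\in\R^{n+1},
$$
so $\nul\Phi\geq n+1$.

A vector is called \emph{normal} if it is orthogonal to $\Phi,\Phi_x,\Phi_y$. The second fundamental form $B$ is traceless, real analytic and not identically zero. A nonzero traceless symmetric $2\times2$ matrix is invertible. Hence for a continuous tangent field $T$,
\begin{equation}\label{B}
B(\cdot,T)\equiv0\quad\Longrightarrow\quad T\equiv0 .
\end{equation}

We write $*df=f_x\,dy-f_y\,dx$, $J(v_1,v_2)=(-v_2,v_1)$ and $\{u,w\}=u_xw_y-u_yw_x$. We also set
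$$
j(u,w)=u\nabla w-w\nabla u,\qquad \omega(u,w)=u*dw-w*du .
$$
If $Lu=Lw=0$ on $\R^2$, then $j(u,w)$ is divergence free and $\omega(u,w)$ is closed. A primitive $\Omega$ of $\omega(u,w)$ satisfies
\begin{equation}\label{prim}
\begin{gathered}
\nabla\Omega=Jj(u,w),\qquad \Delta\Omega=-2\{u,w\},\\
\nabla f\cdot\nabla\Omega=w\{f,u\}-u\{f,w\}\quad\text{for every function }f.
\end{gathered}
\end{equation}

The next lemma is a scalar form of the recursion that produces the nonlocal conservation laws of the sigma model \cite{LP}. It takes the place of the spectral curves of \cite{Hit,KN}.

\begin{lemma}\label{rec}
Let $u$ be a real solution of $Lu=0$ on $\R^2$, not necessarily periodic. Let $Y:\R^2\to\R^{n+1}$ be a primitive of $\omega(u,\Phi)$, and put $u'=\langle Y,\Phi\rangle$. Then $Lu'=0$ and
\begin{equation}\label{tang}
\langle Y,d\Phi\rangle=du'+*du .
\end{equation}
If $u'=\kappa u$ for a real number $\kappa$, then $|Y|^2+u^2$ is constant.
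\end{lemma}

\begin{proof}
Since $\langle dY,\Phi\rangle=-*du$, we have \eqref{tang}. Equivalently,
$$
\langle Y,*d\Phi\rangle=*du'-du .
$$
Apply $d$ to this identity. The term $\langle dY\wedge*d\Phi\rangle=u\langle*d\Phi\wedge*d\Phi\rangle$ vanishes, and we are left with $-Vu'=\Delta u'$. Finally,
$$
\tfrac12d|Y|^2=u\langle Y,*d\Phi\rangle-u'*du=\omega(u,u')-u\,du,
$$
and $\omega(u,\kappa u)=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

There are three steps. The first bounds $\ind\Phi+\nul\Phi$ when the area is small. The second shows that a large negative space for $Q$ forces the metric to have a continuous symmetry. This disposes of index one and reduces the theorem to one configuration of index two in $\Sp^4$. The third step shows that this configuration does not exist.

\subsection{Counting the eigenvalues up to $2$}

\begin{lemma}\label{count}
If $A_g(M)\leq2\pi^2$, then $\ind\Phi+\nul\Phi\leq7$.
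\end{lemma}

\begin{proof}
Suppose instead that $\lambda_7\leq2$. Then $R(z)\geq z^2+7(z-2)_+^2$ for $z\geq0$, and in particular $R(7)\geq224$. By Theorem \ref{known}(4) we have $R\geq\rho$, where
$$
\rho(z)=\begin{cases} z^2+7(z-2)_+^2,&0\leq z\leq7,\\[2pt] \frac7{16}(z+1)^3,&z\geq7.\end{cases}
$$
The function $\rho$ is $C^1$, and at $z=7$ its second derivative jumps from $16$ to $21$. Integrating by parts,
$$
\sum_je^{-t\lambda_j}=\frac{t^3}2\int_0^\infty R(z)e^{-tz}\,dz\geq1+7e^{-2t}+\Big(\frac52+\frac{21}{16t}\Big)e^{-7t}.
$$
Choose $t$ with $e^{-2t}=2/5$. Then $t<0.46$ and $e^{-7t}>0.04$, so the right side exceeds $3.8+5.3\cdot0.04=4.012$. On the other hand,
$$
\sum_{l\geq0}(2l+1)(2/5)^{l(l+1)/2}<1+1.2+0.32+0.029+0.001=2.55,
$$
where $0.001$ bounds the sum of the terms with $l\geq4$. Theorem \ref{known}(3) gives
$$
\frac{A_g(M)}{4\pi}>\frac{4.012}{2.55}>\frac{11}7>\frac\pi2,
$$
a contradiction.
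\end{proof}

\subsection{Symmetries and proof of Theorem \ref{main}}

We now let $Q$ act on periodic $\R^{n+1}$-valued functions, where its index is $(n+1)\ind\Phi$. The comparison of this number with the number of energy-decreasing variations comes from \cite{Kar}. The case $\mathcal N=0$ of the next lemma is an infinitesimal version of the symmetry theorem of Montiel and Ros \cite{MR}.

\begin{lemma}\label{sym}
Let $\mathcal N$ be a linear space of smooth periodic $\R^{n+1}$-valued functions on which $Q$ is negative definite. Suppose that $L\Xi$ is everywhere proportional to $\Phi$ for each $\Xi\in\mathcal N$. Then
$$
\dim\{v\in\R^2:\partial_vV\equiv0\}\geq\dim\mathcal N+n+3-(n+1)\ind\Phi .
$$
\end{lemma}

\begin{proof}
For $c\in\R^{n+1}$ consider the conformal field $U_c=c-\psi_c\Phi=c^T+c^\perp$, split into its tangent and normal parts. We have $|\nabla\psi_c|^2=\frac V2|c^T|^2$ and $\int|\nabla\psi_c|^2=\int V\psi_c^2$. Hence
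$$
Q(U_c)=\int\big(|\nabla\psi_c|^2+V\psi_c^2-V|U_c|^2\big)=-\int V|c^\perp|^2 .
$$
If $c^\perp\equiv0$, then differentiating $c=\psi_c\Phi+c^T$ gives $B(\cdot,c^T)\equiv0$. By \eqref{B} the function $\psi_c$ is constant, hence zero, and $c=0$. So $Q(U_c)<0$ for $c\neq0$.

The fields $U_c$ and $\partial_v\Phi$ are pointwise orthogonal to $\Phi$. The fields $L\Xi$ and $L\partial_v\Phi=(\partial_vV)\Phi$ are proportional to $\Phi$. It follows that
$$
Q(\Xi+U_c+\partial_v\Phi)=Q(\Xi)+Q(U_c)\leq0,
$$
with equality only if $\Xi=0$ and $c=0$.

The triples $(\Xi,c,v)$ form a space of dimension $\dim\mathcal N+n+3$. Require each component of $\Xi+U_c+\partial_v\Phi$ to be orthogonal to the negative eigenfunctions of $L$. These are $(n+1)\ind\Phi$ linear conditions. For a triple satisfying them, $Q$ is also nonnegative, so it vanishes and the field lies in the kernel of $L$. Thus $\Xi=0$, $c=0$ and $\partial_vV\equiv0$.
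\end{proof}

The remaining ingredient is proved in the next subsection.

\begin{theorem}\label{two}
There is no full minimal embedding $\Phi$ of a torus into $\Sp^4$ with $\ind\Phi=2$ and $\nul\Phi=5$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the area is at most $2\pi^2$. By Theorem \ref{known}(1), $\Phi$ is an embedding. We may replace $\Sp^n$ by the great sphere spanned by the image, and then $n\geq3$. If $n=3$, Theorem \ref{known}(2) shows that the image is the Clifford torus, whose area is $2\pi^2$.

Let $n\geq4$, so that $\nul\Phi\geq5$. By Lemma \ref{count}, either $\ind\Phi=1$, or $\ind\Phi=2$, $\nul\Phi=5$ and $n=4$. Theorem \ref{two} rules out the second alternative. In the first, Lemma \ref{sym} with $\mathcal N=0$ shows that $V$ is constant. Then $g$ is flat and $\lambda_1=2$ has multiplicity at least five. A planar lattice with more than four shortest vectors is hexagonal. Hence $A_g(M)=4\pi^2/\sqrt3>2\pi^2$, a contradiction.
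\end{proof}

\subsection{Index two and contradiction}

Throughout this subsection $n=4$ and $\nul\Phi=5$. Thus
\begin{equation}\label{K}
\K=\{\psi_b:b\in\R^5\}.
\end{equation}
Our aim is to find a four-dimensional space $\mathcal N$ for Lemma \ref{sym}. We first single out a coordinate function $s$ and attach to it a quadratic form $C$ on $\R^2$. We show that $C$ is definite and that its sign is given by the parity of the index. Then we construct four fields on which $Q$ is expressed through $-C$.

Consider the skew-symmetric matrices
$$
A_1=\Phi_x\Phi^t-\Phi\Phi_x^t,\qquad A_2=\Phi_y\Phi^t-\Phi\Phi_y^t,
$$
and the \emph{fluxes} $F_\alpha=\int A_\alpha$. They satisfy
\begin{equation}\label{flux}
(F_1b,F_2b)=\int j(\psi_b,\Phi)=-2\int\Phi\,\nabla\psi_b .
\end{equation}
By \eqref{prim}, a primitive of $\omega(\psi_b,\Phi)$ has the form
\begin{equation}\label{linear}
-xF_2b+yF_1b+\text{a periodic function}.
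\end{equation}

\begin{lemma}\label{fluxes}
There is an orthogonal decomposition $\R^5=\R a\oplus E_1\oplus E_2$, with $|a|=1$ and $\dim E_m=2$, such that $F_1a=F_2a=0$ and
$$
F_\alpha|_{E_m}=v^m_\alpha I_m .
$$
Here $I_m$ is a rotation of $E_m$ by a right angle, and $v^m=(v^m_1,v^m_2)\neq0$.
\end{lemma}

\begin{proof}
Since $\partial_xA_1+\partial_yA_2=0$, we can write $A_1=F_1+G_y$ and $A_2=F_2-G_x$ with $G$ periodic. This gives $\int[A_1,A_2]=[F_1,F_2]$. But $[A_1,A_2]=\Phi_y\Phi_x^t-\Phi_x\Phi_y^t$ has integral zero. So $F_1$ and $F_2$ commute. Consequently $\R^5$ is the orthogonal sum of their common kernel $Z$ and of planes of the stated kind. In particular $\dim Z$ is odd, and it suffices to prove $\dim Z\leq2$. For this we use holomorphic sections of the normal bundle, which also play a role in \cite{KW}.

Let $b\in Z$. By \eqref{linear}, the primitives $X_b$ of $\omega(\psi_b,\Phi)$ are periodic, and $\langle X_b,\Phi\rangle\in\K$ by Lemma \ref{rec}. In view of \eqref{K} and \eqref{tang}, exactly one primitive satisfies
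\begin{equation}\label{X}
\langle X_b,\Phi\rangle=0,\qquad\langle X_b,d\Phi\rangle=*d\psi_b .
\end{equation}
Extend $b\mapsto X_b$, $b\mapsto\psi_b$ and the scalar product complex linearly. Put $z=x+iy$ and $W=b-iX_b$. Since $*df=-if_z\,dz+if_{\bar z}\,d\bar z$, equation \eqref{X} gives
$$
\langle W,\Phi_z\rangle=0,\qquad\langle W,\Phi_{\bar z}\rangle=2\partial_{\bar z}\psi_b .
$$
By conformality,
$$
W=\psi_b\Phi+f\Phi_z+\eta_b,\qquad f|\Phi_z|^2=2\partial_{\bar z}\psi_b,
$$
with $\eta_b$ normal. Neither $dW$ nor $\Phi_{z\bar z}$ has a normal component. Hence $(\partial_{\bar z}\eta_b)^\perp=0$, which says that $\eta_b$ is a holomorphic section of the complexified normal bundle.

If $\eta_b\equiv0$, the normal part of $W_z$ gives $f\,\Phi_{zz}^\perp=0$. Then $f\equiv0$, so $\psi_b$ is constant and $b=0$. Thus $b\mapsto\eta_b$ is injective on $Z\otimes\mathbb C$.

An embedded oriented surface in $\Sp^4$ has normal Euler number zero. So the complexified normal bundle is a sum of two holomorphic line bundles of degree zero. Each has at most a one-dimensional space of holomorphic sections. Therefore $\dim Z\leq2$.
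\end{proof}

Put $s=\psi_a$ and $X=X_a$. By \eqref{flux}, the derivatives of $s$ are orthogonal to $\K$. So for each $\theta\in\R^2$ there is a unique periodic $p_\theta$ orthogonal to $\K$ with
$$
Lp_\theta=2\,\theta\cdot\nabla s .
$$
The function $s_\theta=(\theta\cdot\xx)s+p_\theta$ solves $Ls_\theta=0$ on $\R^2$. Define
\begin{equation}\label{C}
C(\theta)=|\theta|^2\int s^2-Q(p_\theta)=\int\big(|\theta|^2s^2-2p_\theta\,\theta\cdot\nabla s\big).
\end{equation}

\begin{lemma}\label{definite}
The quadratic form $C$ is definite.
\end{lemma}

\begin{proof}
Suppose that $C(\theta)=0$ for some $\theta\neq0$. Let $Y$ be a primitive of $\omega(s_\theta,\Phi)$. The gradient
$$
\nabla\big(Y-(\theta\cdot\xx)X\big)=J\big(j(p_\theta,\Phi)-\theta\,s\Phi\big)-\theta X
$$
is periodic. Denote its mean by $(\ell_1,\ell_2)\in\R^5\times\R^5$, and put $\theta'=(\langle\ell_1,a\rangle,\langle\ell_2,a\rangle)$. Then
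$$
\theta'\cdot J\theta=\int\big(\theta\cdot j(p_\theta,s)-|\theta|^2s^2\big)=-C(\theta)=0 .
$$
So $\theta'=\kappa\theta$ for some real $\kappa$.

Since $\langle X,\Phi\rangle=0$, the function $\langle Y,\Phi\rangle$ equals $x\psi_{\ell_1}+y\psi_{\ell_2}$ plus a periodic function. By Lemma \ref{rec} it is annihilated by $L$. Hence $\partial_x\psi_{\ell_1}+\partial_y\psi_{\ell_2}$ is the image under $L$ of a periodic function, and is orthogonal to $\K$. By \eqref{flux} this means $F_1\ell_1+F_2\ell_2=0$. Solving this equation on each plane $E_m$, we find $b\in E_1\oplus E_2$ such that
$$
(\ell_1,\ell_2)=(\theta'_1a,\theta'_2a)+(-F_2b,F_1b).
$$

Now apply Lemma \ref{rec} to $u=s_\theta-\psi_b$. By \eqref{linear}, $u'$ equals $(\theta'\cdot\xx)s$ plus a periodic function. So $u'-\kappa u\in\K$. By \eqref{K} we can choose the constant in the primitive so that $u'=\kappa u$. The lemma then shows that $u$ is bounded on $\R^2$, which is false because $\theta\neq0$.
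\end{proof}

\begin{lemma}\label{parity}
The sign of $C$ is $(-1)^{\ind\Phi}$.
\end{lemma}

\begin{proof}
Choose a vector of $\Gamma$ parallel to neither $v^1$ nor $v^2$. Rotate the coordinates so that it becomes $(0,h)$ with $h>0$. Then $F_1$ is invertible on $E_1\oplus E_2$. For real $r$ consider, on real periodic functions,
$$
L_r=e^{-rx}Le^{rx}=L-2r\partial_x-r^2 .
$$

Fix a positive operator $P=-\Delta+W_0$ with $W_0$ smooth and periodic. Then $P^{-1}L_r$ is a compact perturbation of the identity of $H^2(M)$. When it is invertible, let $\sigma(r)=\pm1$ be its Leray--Schauder degree. Thus $\sigma(r)=(-1)^\beta$, where $\beta$ is the total algebraic multiplicity of the negative eigenvalues. The degree is constant along paths of invertible operators of this kind. In particular it does not depend on $P$. We compute it for large $r$, show that it does not change on $(0,\infty)$, and then compute it for small $r$.

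\smallskip
\emph{Large $r$.} We use the complex quasimomentum estimate of Thomas \cite{Tho}. The operator $L_r+V$ multiplies $e^{i\xi\cdot\xx}$ by
$$
(\xi_2-r-i\xi_1)(\xi_2+r+i\xi_1).
$$
Here $\xi_2\in\frac{2\pi}h\mathbb Z$. For $r\in\frac{2\pi}h(\mathbb N+\frac12)$ the modulus of this number is at least $|\xi_2^2-r^2|\geq\pi r/h$. If also $\pi r/h>\max V$, then $L_r+tV$ is invertible for $0\leq t\leq1$. So we may compute $\sigma(r)$ from $L_r+V$, with $P=1-\Delta$. This operator is negative on the constants. It has positive determinant on each plane spanned by $\cos\xi\cdot\xx$ and $\sin\xi\cdot\xx$. Hence $\sigma(r)=-1$.

\smallskip
\emph{No change of sign.} By the analytic Fredholm theorem, $L_r$ is invertible outside a discrete set. Let $r_0$ be a point of that set. Split $H^2(M)=H_0\oplus H_1$ by the Riesz projection of $P^{-1}L_{r_0}$ at zero, so that $H_0$ is finite dimensional. For $r$ near $r_0$, let $m(r):H_0\to H_0$ be the Schur complement of the $H_1$ block of $P^{-1}L_r$. Up to unipotent triangular factors, analytic in $r$, the operator $P^{-1}L_r$ is the direct sum of $m(r)$ and of that block. Therefore
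\begin{equation}\label{schur}
\sigma(r)=\deg\big(P^{-1}L_{r_0}|_{H_1}\big)\,\sgn\det m(r)
\end{equation}
for $r\neq r_0$ near $r_0$.

The order of the zero of $\det m$ at $r_0$ is the algebraic multiplicity of the pencil $L_r$ there \cite{GS}. A Jordan chain $u_0,\dots,u_k$ of the pencil corresponds to the solution $e^{r_0x}\sum_i x^iu_{k-i}/i!$ of $Lu=0$. So this order equals the dimension of
$$
\mathcal S=\{u\in\mathcal E:Lu=0\},
$$
where $\mathcal E$ is the space of finite sums $e^{r_0x}\sum_ix^if_i$ with real, smooth, periodic $f_i$.

Let $r_0>0$. A closed form $\alpha_1dx+\alpha_2dy$ with coefficients in $\mathcal E$ has the primitive $\int_0^\infty\alpha_1(x-t,y)\,dt$, which lies in $\mathcal E$. With this choice of primitive, Lemma \ref{rec} defines a linear map $u\mapsto u'$ of $\mathcal S$ into itself. If $u'=\kappa u$ with $\kappa$ real, then $|Y|^2+u^2$ is constant. It tends to zero as $x\to-\infty$, so $u=0$. The map has therefore no real eigenvalue, and $\dim\mathcal S$ is even. By \eqref{schur}, $\sigma$ does not change at $r_0$. We conclude that $\sigma(r)=-1$ for every $r>0$ at which it is defined.

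\smallskip
\emph{Small $r$.} Use \eqref{schur} at $r_0=0$, with $P=L+c$ for a large constant $c$. Then $H_0=\K$, and the first factor is $(-1)^{\ind\Phi}$. Let $\Pi$ be the $L^2$-orthogonal projection onto $\K$, and let $L^{-1}$ denote the inverse of $L$ on $\K^\perp$, extended by zero. On $\K$,
$$
c\,m(r)=-2r\,\Pi\partial_x-r^2-4r^2\,\Pi\partial_xL^{-1}\partial_x+O(r^3).
$$
Write the associated bilinear form in a basis consisting of $s$ and four functions $\psi_b$ with $b\perp a$. By \eqref{C}, the diagonal entry of $s$ is $-r^2C(e_1)+O(r^3)$, where $e_1=(1,0)$. The other entries in the row and column of $s$ are $O(r^2)$. The remaining $4\times4$ block is $rS+O(r^2)$, where $S$ is skew-symmetric and, by \eqref{flux}, invertible. So the determinant is
$$
-C(e_1)\det S\;r^6+O(r^7),\qquad\det S>0 .
$$
By Lemma \ref{definite}, $C(e_1)\neq0$. Hence $-1=\sigma(r)=-(-1)^{\ind\Phi}\sgn C(e_1)$.
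\end{proof}

The fields in the next lemma come from linearizing a double Moutard transformation \cite{Mou}. They have to be corrected in order to be periodic, and the correction is what makes $C$ appear.

\begin{lemma}\label{moutard}
For $b\in\R^5$ and $1\leq i\leq5$ put $\theta_i=(-(F_2b)_i,(F_1b)_i)\in\R^2$. There is a smooth periodic $\R^5$-valued function $\Xi_b$, linear in $b$, such that
$$
L\Xi_b=-4\{s,\psi_b\}\Phi,\qquad Q(\Xi_b)=-\sum_{i=1}^5C(\theta_i).
$$
\end{lemma}

\begin{proof}
Write $\psi=\psi_b$ and $j=j(s,\psi)$. By \eqref{linear}, $\omega(\psi,\Phi)$ has a primitive $Y$ with components $Y_i=\theta_i\cdot\xx+Y_i^0$, where $Y_i^0$ is periodic with mean zero. Let $\Xi_b$ have the components
$$
\Xi_i=sY_i-\psi X_i-s_{\theta_i}=\zeta_i-p_{\theta_i},\qquad\zeta_i=sY_i^0-\psi X_i .
$$
The second expression shows that they are periodic. From the first expression and \eqref{prim},
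\begin{align*}
-L\Xi_b&=s\Delta Y-\psi\Delta X+2\nabla s\cdot\nabla Y-2\nabla\psi\cdot\nabla X\\
&=-2s\{\psi,\Phi\}+2\psi\{s,\Phi\}+2\big(\Phi\{s,\psi\}-\psi\{s,\Phi\}\big)\\
&\qquad-2\big(\Phi\{\psi,s\}-s\{\psi,\Phi\}\big)\\
&=4\{s,\psi\}\Phi .
\end{align*}

To compute $Q$, put $D_i=s\nabla Y_i^0-\psi\nabla X_i$. Using $Ls=L\psi=0$ and $2\psi\nabla s=\nabla(s\psi)-j$, we integrate by parts and find
\begin{align*}
Q(\zeta_i)&=\int\big(|D_i|^2-2X_i\,\nabla Y_i^0\cdot j\big),\\
-2Q(\zeta_i,p_{\theta_i})&=-4\int\zeta_i\,\theta_i\cdot\nabla s=\int\big(2s\,\theta_i\cdot D_i-2X_i\,\theta_i\cdot j\big).
\end{align*}
Add these two identities to $Q(p_{\theta_i})=\int s^2|\theta_i|^2-C(\theta_i)$. The result is
$$
Q(\Xi_i)+C(\theta_i)=\int\big(|s\nabla Y_i-\psi\nabla X_i|^2-2X_i\,\nabla Y_i\cdot j\big).
$$
By \eqref{prim}, $s\nabla Y_i-\psi\nabla X_i=-\Phi_i\,Jj$. By \eqref{X}, $\langle X,dY\rangle=\psi\langle X,*d\Phi\rangle=-\psi\,ds$. Summing over $i$ we obtain
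$$
Q(\Xi_b)+\sum_iC(\theta_i)=\int\big(|j|^2+2\psi\nabla s\cdot j\big)=\int\nabla(s\psi)\cdot j=0,
$$
since $j$ is divergence free.
\end{proof}

\subsection*{Proof of Theorem \ref{two}}
Suppose that $\ind\Phi=2$. By Lemmas \ref{definite} and \ref{parity}, $C$ is positive definite. For a nonzero $b\in E_1\oplus E_2$ the vectors $\theta_i$ of Lemma \ref{moutard} do not all vanish, so $Q(\Xi_b)<0$. Apply Lemma \ref{sym} to $\mathcal N=\{\Xi_b:b\in E_1\oplus E_2\}$. Since $4+7-10=1$, there is $v\neq0$ with
$$
\partial_vV\equiv0 .
$$

Translations in the direction $v$ are thus isometries of $g$. The eigenvalue $\lambda_1$ is simple, so its eigenfunction satisfies $\partial_v\phi_1=0$. The operator $\partial_v$ acts skew-symmetrically on $\K$, so its kernel there has odd dimension. The elements of that kernel are functions of one variable solving a second order linear differential equation, so the dimension is one. The function $\partial_vs$ belongs to $\K$ and is orthogonal to $\K$, hence it vanishes. Therefore
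$$
\K=\R s\oplus\partial_v\K .
$$
It follows that $\Delta X=-2\{s,\Phi\}$ is the derivative in the direction $v$ of a periodic function. Hence $\int\phi_1\Delta X=0$. In the expansion $X=\sum_kc_k\phi_k$ in eigenfunctions of $g$, with $c_k\in\R^5$, this says that $c_1=0$.

Because $\Phi$ is conformal, $\Delta_gX$ is a tangent field of length $2|\nabla s|_g$. Also $|\nabla X|_g^2=2s^2+|\nabla s|_g^2$. Consequently
\begin{align*}
\sum_k\lambda_k(\lambda_k-2)|c_k|^2&=\int_M\big(|\Delta_gX|^2-2|\nabla X|_g^2\big)\,dA_g\\
&=2\int_M\big(|\nabla s|_g^2-2s^2\big)\,dA_g=0 .
\end{align*}
No term on the left is negative, so $c_k=0$ whenever $\lambda_k\notin\{0,2\}$. Thus $X$ differs by a constant from the tangent field $T=-\frac12\Delta_gX$.

The differential $dX=s*d\Phi-\Phi*ds$ has no normal component. Hence $B(\cdot,T)\equiv0$, and $T\equiv0$ by \eqref{B}. Since $|T|=|\nabla s|_g$, the function $s$ is constant, and therefore zero. This contradicts the fullness of $\Phi$. \qed

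\end{document}
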